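\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Setup}[Theorem]{Set-up}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\wa}{\widehat\alpha}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{The Nagata-type conjecture for very general lines in $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of Guardo, Harbourne and Van Tuyl: for all sufficiently large $s$, the Waldschmidt constant of $s$ very general lines in $\PP^3_{\CC}$ is the largest real root of $t^3-3st+2s$. In particular, this constant is a cubic irrational, and the symbolic Rees algebra of the lines is not finitely generated.
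\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is an interpolation problem for lines.

\begin{Question}\label{Q}
Let $L_1,\ldots,L_s$ be very general lines in $\PP^3_{\CC}$. How small can the degree of a surface be, if it has multiplicity at least $m$ along every $L_i$?
\end{Question}

Let $I$ be the ideal of the union of the lines. The answer to Question~\ref{Q} is the initial degree $\alpha(I^{(m)})$ of the symbolic power $I^{(m)}=\bigcap I(L_i)^m$. Hartshorne and Hirschowitz computed it for $m=1$ \cite{HH}. For large $m$ it is governed by the \emph{Waldschmidt constant}
$$\wa(I)=\lim_{m\to\infty}\frac{\alpha(I^{(m)})}{m}=\inf_{m}\frac{\alpha(I^{(m)})}{m}.$$
Forms of degree $tm$ depend on about $t^3m^3/6$ parameters, and each line imposes about $(3t-2)m^3/6$ conditions. This count gives
\begin{equation}\label{upper}
\wa(I)\le t_s,\qquad\text{where $t_s$ is the largest real root of } t^3-3st+2s;
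\end{equation}
see \cite{GHV} and \cite[Theorem 2.5]{DHST}. In 2012, Guardo, Harbourne and Van Tuyl predicted that this bound is sharp.

\begin{Conjecture}[{\cite[Conjecture 5.5]{GHV}}]\label{C}
For all sufficiently large $s$, the ideal $I$ of $s$ very general lines in $\PP^3$ satisfies $\wa(I)=t_s$.
\end{Conjecture}

This is the analogue for lines of Nagata's conjecture for points in the plane. Dumnicki, Harbourne, Szemberg and Tutaj-Gasi\'nska extended it to $r$-planes in $\PP^n$ \cite[Conjecture C]{DHST}. Very recently the case $r=0$, including Nagata's conjecture itself, was proved by OpenAI \cite{O1,O2,O3}; see also the accounts of Tevelev \cite{T} and Ito \cite{I}. Those proofs use changes of coordinates which take points to points but do not take lines to lines. For lines in $\PP^3$, the following was known:
\begin{itemize}
\item the value of $\wa(I)$ for $s\le 6$ \cite{DHST,DHRST}, which equals $t_s$ only for $s\le2$;
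\item the bound $\wa(I)\ge\lfloor\sqrt{2.5s}\rfloor$ for $s\ne4,7,10$ \cite{DFST}, to be compared with $t_s\sim\sqrt{3s}$;
\item sharper bounds for individual $s$, found by an algorithm, such as $\wa(I)\geq 38.022$ for $s=500$, where $t_s\approx38.392$ \cite{DFST}.
\end{itemize}

We prove that, for all sufficiently large $s$,
\begin{itemize}
\item $\wa(I)=t_s$, so that Conjecture~\ref{C} holds (Theorem~\ref{main});
\item a surface of degree $d$ with multiplicities $m_i$ along the $L_i$ satisfies $sd>t_s\sum m_i$ (Corollary~\ref{strict});
\item the symbolic Rees algebra of $I$ is not finitely generated (Corollary~\ref{rees}).
\end{itemize}
We do not make the threshold for $s$ explicit, and we do not treat the other cases of \cite[Conjecture C]{DHST}.

The starting point is the idea with which Fouli, Mantero and Xie proved Chudnovsky's conjecture for very general points \cite[Theorems 2.4 and 2.8]{FMX}. The existence of a hypersurface with given degree and multiplicities is a closed condition, so one special configuration bounds all symbolic powers of a very general one. They specialize to a star configuration. For lines, a specialization in which two lines meet already lowers the count behind \eqref{upper}, as observed in \cite{DFST}. We therefore specialize the lines and the space of polynomials together, in such a way that no conditions are lost to leading order.

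Several tools are borrowed. Moving lines onto a quadric, and letting two lines collide, go back to \cite{HH}. Cutting Newton polytopes is Dumnicki's method \cite{D}, and the use of different speeds in Lemma~\ref{horizontal} is a form of the differential Horace method \cite{AH,E}. Shaking polytopes and degenerating a cubic by means of theta functions are taken from \cite{O1,O2,O3,T,I}. The case of triangles in Proposition~\ref{polygon} is essentially \cite[Proposition 8.1]{I}.

Section 2 collects the rules of specialization. Section 3 shows that general points impose the expected conditions on certain polytopes of height one. Section 4 turns lines into general points inside layers of height at most one, and balances the layers with lines that straddle their common faces. Section 5 reduces Conjecture~\ref{C} to that situation.

\section{General conditions on Newton polytopes}

\begin{Setup}\label{setup}
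Let $n\le 3$. We consider complex Laurent polynomials in the first $n$ of the variables $X,Y,Z$, and write $x,y,z$ for the corresponding coordinates on $\RR^n$. We call $z$ the \emph{level}. Polytopes are convex and have real vertices, $\vol$ is $n!$ times Euclidean volume, and $r_+=\max(r,0)$.

A \emph{frame} is a pair $(m,v)$ with $m\in\RR_{>0}$ and $v\in\RR^n$. In this frame the monomial with exponent $\mathbf i$ has \emph{position} $p_{\mathbf i}=(\mathbf i-v)/m$. For a polytope $P$, let $V(P)$ be the span of the monomials with position in $P$. We impose conditions of the following types on $V(P)$. Each condition has its own nonzero constants.
\begin{itemize}
\item A \emph{point of weight $u$}: multiplicity $>mu$ at a point of $(\CC^*)^n$. The weight is $1$ unless stated otherwise.
\item A \emph{line}: multiplicity $>m$ along $\{Y=c,\ Z=c'+c''X\}$.
\item A \emph{leg}: multiplicity $>m$ along $\{Y=c,\ X=c'\}$.
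\item An \emph{arm}: multiplicity $>m$ along $\{Y=c,\ Z=c'\}$.
\item A \emph{profile} $\psi$, where $\psi(x,z)\ge0$ is convex: the coefficient of the monomial in $X,Z$ with position $(x,z)$ vanishes to order at least $m\psi(x,z)$ at $Y=c$.
\end{itemize}
A list $\cC$ of types of conditions \emph{kills} $P$ if, in every frame, there is a choice of constants for which no nonzero element of $V(P)$ satisfies $\cC$. We say that $P$ is \emph{full} if $\vol P$ is an integer and $\vol P$ points kill $P$. For example, an interval of integer length is full.
\end{Setup}

Killing is invariant under translation. Points of weight $u$ kill $P$ exactly when as many points of weight $1$ kill $u^{-1}P$. The group $GL_n(\ZZ)$ acts by monomial substitutions and preserves points, while the maps $y\mapsto\pm y+ix+jz$ with $i,j\in\ZZ$ preserve all five types. A leg imposes a point on the coefficient of each power of $Z$. Hence, if $Q$ is a full polygon, then $\vol Q$ legs kill $Q\times[0,h]$. The same holds for arms and prisms in the $x$-direction.

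\begin{Remark}\label{closed}
In a fixed frame, $\cC$ is a linear system whose coefficients are regular functions of the constants. As in \cite[Theorem 2.4]{FMX}, the locus where it has a nonzero solution is defined by minors. Thus, if $\cC$ kills $P$, a general choice of constants admits no nonzero solution.

If $\cC$ does not kill $P$, then in some frame every choice admits one. We may then let the constants depend on a real parameter $\tau\to0^+$, normalize the solutions $F_\tau$ in a suitable basis, and pass to a convergent subsequence. The limit is nonzero, and multiplicities can only increase. All limits below are taken in this sense.
\end{Remark}

Our first rule distributes the conditions among the cells of a subdivision.

\begin{Lemma}\label{cut}
Let $\phi_1,\ldots,\phi_r$ be affine functions, let $\phi=\max\phi_i$, and let $P_i=P\cap\{\phi=\phi_i\}$. Give each condition of $\cC$ to one cell. In addition:
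\begin{enumerate}[(a)]
\item if $\phi_j-\phi_i-z$ is constant, each line or leg given to $P_j$ contributes a leg to $P_i$;
\item if $\phi_j-\phi_i-x$ is constant, each line given to $P_j$ contributes an arm to $P_i$, and each profile given to $P_j$ contributes the same profile to $P_i$.
\end{enumerate}
If every cell is killed by its resulting list, then $\cC$ kills $P$.
\end{Lemma}

\begin{proof}
Suppose not. Let $g_i$ be the gradient of $\phi_i$. Choose general constants, and translate the conditions given to $P_i$ by $\tau^{-g_i}\in(\CC^*)^n$. Write a solution as
$$F_\tau=\sum c_{\mathbf i}(\tau)\,\tau^{m\phi(p_{\mathbf i})}\mathbf X^{\mathbf i},\qquad \max|c_{\mathbf i}(\tau)|=1,\qquad c_{\mathbf i}(\tau)\to c_{\mathbf i}.$$
After multiplication by a power of $\tau$, the polynomial $F_\tau(\tau^{-g_i}\mathbf X)$ tends to $F_i=\sum_{p_{\mathbf i}\in P_i}c_{\mathbf i}\mathbf X^{\mathbf i}$. Hence $F_i$ satisfies the conditions given to $P_i$.

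In these coordinates, a line given to $P_j$ has equation $\tau Z=c'+c''X$ in case (a), and $Z=c'+\tau c''X$ in case (b). It tends to a leg or an arm, respectively. Legs are invariant under scaling of $Z$, and profiles under scaling of $X$. So each $F_i$ satisfies its list with general constants, and is zero. But some $c_{\mathbf i}$ is nonzero.
\end{proof}

The lemma applies to a cut by a plane. It also applies to a \emph{fan} of half-planes around a line, provided that all angles are less than $\pi$, because such a fan is pulled back from the normal fan of a polygon.

To \emph{shake} $P$ in $y$ is to slide each chord parallel to the $y$-axis until its lower end has $y=0$. Shaking in $x$ and in $z$ are defined in the same way. Shaking preserves volume, convexity and inclusions. If only one facet bounds $P$ from below in the chosen direction, shaking is an affine shear.

\begin{Lemma}\label{rules}
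\begin{enumerate}[(a)]
\item If a list of points kills a shaking of $P$, it kills $P$. For shaking in $x$ or $y$, the list may also contain legs.
\item If $Q\subset\RR^{n-1}$ is full and $p\in Q$, then the pyramid with base $Q\times\{0\}$ and apex $(p,1)$ is full.
\item Suppose $P\subset\{y\ge0\}$. If $\cC$ kills $P\cap\{y\ge\sum\psi_i\}$, then $\cC$ and the profiles $\psi_i$ together kill $P$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Substitute $Y=1+\tau Y'$. The coefficient of a fixed monomial in the other variables ranges over $Y^j\CC[Y]_{\le d}$, where $d/m$ is at most the length of the chord. This space has the basis $(1+\tau Y')^jY'^i$, $0\le i\le d$, which tends to $1,Y',\ldots,Y'^d$. Now apply Remark~\ref{closed}.

(b) Call the last variable $W$, and put the points on $W=1$. A nonzero solution has the form $(W-1)^jG$, with $j\le m$ and $G|_{W=1}\ne0$. The monomials of $G|_{W=1}$ have positions in the slice at height $j/m$, which is a translate of $(1-j/m)Q$. Moreover, $G|_{W=1}$ has multiplicity $>m-j$ at the points. For $j<m$ this is excluded for general points, since $Q$ is full. For $j=m$ we would have a monomial vanishing on the torus.

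(c) Let the constants $c$ of the profiles be distinct and tend to $0$.
\end{proof}

\section{General points on polygons and on polytopes of height one}

All squares in this paper have sides parallel to the coordinate axes. We first need a Nagata-type statement for real polygons that is uniform in their shape.

\begin{Proposition}\label{polygon}
A polygon $P$ of integer volume, with at most $\nu$ vertices, is full if it contains a square of side $R_\nu=3\cdot6^{\nu-3}$.
\end{Proposition}

\begin{proof}
We use induction on $\nu\ge3$. Let $N=\vol P$. Shaking does not increase the number of vertices, and it lowers that number when two non-adjacent vertices lie on one of the chords. After shaking in $y$ and then in $x$, we may assume that $P$ lies in the first quadrant and contains $[0,x]\times[0,y]$ whenever it contains $(x,y)$.

\emph{Step 1.} Let $Q=\conv\{(0,0),(3,0),(0,2)\}$ and $P_\eta=\{p\mid p+\eta Q\subset P\}$. Let $H\ge R_\nu/3$ be the largest $\eta$ with $P_\eta\neq\emptyset$. For $0\le\eta\le H$ the set $P_\eta$ contains the origin. Put
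$$f(\eta)=\max_{P_\eta}(2x+3y).$$
The function $f$ is concave, and $f(\eta)\ge6(H-\eta)$. The Euclidean area of $P_\eta$ decreases at the rate $2V(P_\eta,Q)=f(\eta)$, where $V(\,,\,)$ is mixed area. Hence the polygon $\{0\le y\le H,\ 0\le x\le f(y)\}$ has volume $N$.

This polygon has at most $\nu$ vertices. Indeed, $f$ has a corner only where $P_\eta$ loses an edge, and lost edges do not return. Just before $\eta=H$ at least three edges remain, and at least four if $f(H)>0$.

If $\nu=3$, put $\lambda=0$. If $\nu>3$, choose $\lambda\in(1,2]$ with $\lambda H^2\in\ZZ$. In the latter case $\Delta=\conv\{(0,0),(\lambda H,0),(0,H)\}$ is full by induction. Set $f_1(y)=f(y)-\lambda(H-y)$ and
$$P^\sigma=\{0\le y\le H,\ 0\le x-\sigma y\le f_1(y)\}.$$
Its volume is $N'=N-\lambda H^2$.

\emph{Step 2. If $P$ is not full, then no $P^\sigma$ with $\sigma\in\RR$ is full.}
Fix a frame in which every choice of $N$ points admits a nonzero solution. By the shape of $P$, after dividing by a monomial we may take $v=0$. For small $q>0$, embed $\CC^*/q^{\ZZ}$ as the cubic
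$$C:\quad g=Y^2-4X^3+g_2X+g_3=0,\qquad g_3\neq0.$$
Let $\zeta$ be the coordinate on $\CC^*$, so that $\zeta=1$ is the point at infinity. Fix $0<\gamma<\theta<1$ and put $\zeta_0=q^\gamma$.

If $\lambda>0$, take local coordinates $(\xi,g)$ on $\CC^2$ at $\zeta_0\in C$. Place $\lambda H^2$ of the points at $(\tau\xi_i,\tau^\lambda\eta_i)$, with $(\xi_i,\eta_i)$ general. Let $a_{ij}(\tau)$ be the Taylor coefficients of a normalized solution, and put $D=\lambda mH$. Then
$$F_\tau(\tau\xi,\tau^\lambda\eta)=\sum_{i+\lambda j\le D}a_{ij}(\tau)\tau^{i+\lambda j}\xi^i\eta^j+o(\tau^D).$$
As $\Delta$ is full, each coefficient of this sum is $o(\tau^D)$. The limit therefore lies in the subspace $V'\subset V(P)$ defined by $a_{ij}=0$ for $i+\lambda j\le D$. If $\lambda=0$, put $V'=V(P)$. In both cases $V'$ contains a nonzero solution for any $N'$ points.

Let $g^jG\in V'$ with $g\nmid G$. Since $g$ has Newton polygon $Q$, the polynomial $G$ is supported in $mP_{j/m}$. Thus $j\le mH$, and $G|_C$ has a pole of order at most $d_j=\lfloor mf(j/m)\rfloor$ at infinity. It has a zero of order at least $e_j=\lceil\lambda(mH-j)\rceil$ at $\zeta_0$.

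Choose a basis of $V'$ adapted to the powers of $g$, and move the $N'$ points towards $C$ by the substitution $g=\tau Y$. In the limit we obtain a nonzero function $\sum_j\varphi_j(\zeta)Y^j$ with multiplicity $>m$ at any $N'$ prescribed points $(\zeta,Y)$. Each $\varphi_j$ is an elliptic function with the pole and zero just described.

Now put $\zeta=q^\theta X$ and let $q\to0$. The function
$$\vartheta(\zeta)=\prod_{i\ge0}(1-q^i\zeta)(1-q^{i+1}/\zeta)$$
satisfies $\vartheta(q\zeta)=-\zeta^{-1}\vartheta(\zeta)$. Both $\vartheta(\zeta)$ and $\vartheta(\zeta/\zeta_0)$ tend to $1$, locally uniformly in $X\in\CC^*$. Drop the index $j$ and put $w=d-e$. The function $\varphi(\zeta)\vartheta(\zeta)^{d}\vartheta(\zeta/\zeta_0)^{-e}=\sum b_kX^k$ is holomorphic on $\CC^*$, and the functional equation gives
$$b_{k+w}=(-1)^wq^{\,k+\gamma e+\theta w}\,b_k.$$
For $w>0$ there is one basic solution for each residue class modulo $w$. Divided by its largest coefficient, it tends to a nonzero Laurent polynomial whose exponents satisfy
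$$-\theta w-\gamma e\le k\le(1-\theta)w-\gamma e.$$
These limits are linearly independent. For $w=0$ only $k=-\gamma e$ can occur, and for $w<0$ we have $\varphi=0$. The displayed interval grows when $d$ increases or $e$ decreases, so the roundings may be removed. Hence $N'$ points fail to kill
$$\{0\le y\le H,\ -\theta f_1(y)\le x+\gamma\lambda(H-y)\le(1-\theta)f_1(y)\}$$
in the frame $(m,0)$.

If $\nu=3$, then $f_1$ is affine, and this polygon is a translate of $P^\sigma$ with $\sigma=\theta f(0)/H$. If $\nu>3$, the conclusion also holds for $\theta=1$, because a polygon with $\theta$ close to $1$ contains no additional positions of monomials. For $\theta=1$, reflection in $x$ gives a translate of $P^\sigma$ with $\sigma=-\gamma\lambda$. In both cases $\sigma$ ranges over an interval of length greater than $1$. Integer shears give all other values of $\sigma$.

\emph{Step 3.} If $\nu=3$, take $\sigma=N/H$. Then $P^\sigma$ has vertices $(0,0)$, $(N/H,0)$ and $(N,H)$. Shaking in $y$ gives a pyramid of height one over $[0,N]$, which is full.

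If $\nu>3$, take $\sigma=f_1(0)/H$. Then $P^\sigma$ has the vertices $(0,0)$, $(f_1(0),0)$ and $(f_1(0),H)$, so it contains a square of side $H/2\ge R_{\nu-1}$. Either it is a triangle, or shaking in $y$ lowers its number of vertices. So it is full by induction.
\end{proof}

Put $R=R_{16}$. A polygon is \emph{large} if it contains a square of side $R$. A \emph{slice} of a three-dimensional polytope is its intersection with a plane of constant level.

\begin{Lemma}\label{spindle}
Let $P\subset\{0\le z\le1\}$ have integer volume, at most ten facets, and a large slice. Let $A,E\in P$ have levels $0$ and $1$, with $E-A\in\ZZ^3$. If every facet contains $A$ or $E$, then $P$ is full.
\end{Lemma}

\begin{proof}
After an integer shear and a translation, $A=(0,0,0)$ and $E=(0,0,1)$. The facets bounding $P$ from below in $z$ contain $A$, those bounding it from above contain $E$, and the others contain both. So the length of the chord over $(x,y)$ is $1$ minus a positively homogeneous function. Shaking in $z$ therefore gives a pyramid of height one over the projection of $P$. This projection is large and has at most $16$ vertices. Apply Proposition~\ref{polygon} and Lemma~\ref{rules}.
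\end{proof}

We call $AE$ the \emph{axis}. The next two results cut polytopes into pieces which, after shaking, have an axis.

\begin{Lemma}\label{prism}
Let $\Delta$ be a triangle in the $(y,z)$-plane with vertices $A,B,C$ at levels $0$, $z_B\in[0,1]$ and $1$. Suppose that $B$ is at distance at least $5R$ from $AC$ in the $y$-direction. Let
$$P=\{(y,z)\in\Delta,\ x_1(y,z)\le x\le x_2(y,z)\},$$
where $x_1,x_2$ are affine and $x_2-x_1\ge5R$ on $\Delta$. Assume that $z_B\in\{0,1\}$, or that $x_2-x_1$ does not increase as one moves from $AC$ towards $B$ in the $y$-direction. If $\vol P$ is an integer, then $P$ is full.
\end{Lemma}

\begin{proof}
If $z_B\in\{0,1\}$, we can rename the two vertices of equal level so that the second assumption holds. Reflect so that $B$ lies on the side of larger $y$, and shake in $x$. The facet over $AC$ is then the only lower facet in $y$. After shaking in $y$, we have a polytope of the same form with $x_1=0$, $A=(0,0,0)$ and $C=(0,0,1)$.

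Let $A',B',C'$ be the opposite ends of the three edges parallel to the $x$-axis. Cut by the plane $AB''C'$, where $B''\in BB'$ is within distance $1$ of the midpoint and is chosen to make both volumes integers. The piece $\conv(A,B,B'',C,C')$ has axis $AC$, and its slice at level $z_B$ is large. Every facet of the other piece contains $A'$ or $C'$. Reflect that piece in $x$ and shake in $x$. This moves the facet $A'B'C'$ to $x=0$, after which $A'C'$ is an axis and the slice at level $z_B$ is large. Apply Lemmas~\ref{spindle} and~\ref{cut}.
\end{proof}

\begin{Proposition}\label{strip}
Put $R^*=12R$, and let
$$P=\{0\le z\le1,\ 0\le x\le w(z),\ 0\le y\le\min(g(z),\lambda(x,z))\},$$
where $w,\lambda$ are affine and $g$ is concave and piecewise affine. The bound $\lambda$ may be absent. Assume that:
\begin{enumerate}[(i)]
\item $w\ge R^*$ and $\min(g,\lambda)\ge R^*$ throughout;
\item $g$ is affine, or it has exactly one corner, which is at a level $z_B\ge1/3$ and at least $R^*$ above the chord of the graph of $g$;
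\item $\lambda(0,0)=g(0)$, and $\lambda\ge g$ for $x\ge2$.
\end{enumerate}
If $\vol P$ is an integer, then $P$ is full.
\end{Proposition}

\begin{proof}
Put $r=3R$, $A=(0,g(0),0)$ and $A'=(w(0),g(0),0)$. We cut off cells one after another. Each cell involves one new parameter, which we choose within $1$ of the indicated value so that the cell has integer volume. This is possible because the volume is affine in that parameter, with slope at least $1$ in absolute value.

\emph{Step 1.} Suppose that $g$ has a corner. Let
$$E=(r,g(1),1),\qquad B_i=(\xi_i,g(z_B),z_B),\qquad D=(0,\eta,1),$$
where $\xi_1\approx2r$, $\xi_2\approx r/6$ and $\eta\approx2r$. Take the fan of half-planes around $AE$ through $A',B_1,B_2,D$. Projected along $AE$ to level $0$, with origin $A$, these points have signs $(+,0)$, $(+,+)$, $(-,+)$, $(-,-)$. So all angles are less than $\pi$.

The cell between $A'$ and $B_1$ is a triangular prism with left end $AB_1E$. The cell between $B_1$ and $B_2$ is the tetrahedron $AB_1B_2E$. The bound $\lambda$ cuts neither of them, as one checks at their vertices using (iii). The prism is full by Lemma~\ref{prism}, since $\xi_1>rz_B$. Shaking the tetrahedron in $x$ and then in $y$ moves $AE$ onto the $z$-axis and makes the slice at level $z_B$ a large right triangle. So the tetrahedron is full.

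The cell between $B_2$ and $D$ lies in $\{x\le rz,\ y>0\}$. All its facets contain $A$ or $E$, and the plane $AED$ gives its only lower facet in $y$. After shaking in $y$ we have $E-A=(r,0,1)$. The top slice contains the image of the triangle with vertices $D$, $(0,R^*,1)$ and $E$, so it is large. This cell is therefore full.

The remaining cell has the original form, with $g$ replaced by its chord and $\lambda$ given by the plane $AED$. So from now on $g\ge4r$ is affine, $\lambda(0,0)=g(0)$, $\lambda\ge g$ for $x\ge r$, and $\lambda\ge2r-1$ throughout.

\emph{Step 2.} Let
$$O=(0,0,0),\quad O_1=(0,0,1),\quad E_0=(r,0,1),\quad B_3=(\xi_3,0,0),\quad D_0=(0,\eta_0,1),$$
where $\xi_3\approx r$ and $\eta_0\approx r$. Take the fan around $AE_0$ through $A',B_3,D_0$. The projected directions are $(1,0)$, $(\xi_3,-g(0))$ and $(-r,\eta_0)$. The angles are less than $\pi$ because $\xi_3\eta_0<rg(0)$.

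The cell between $A'$ and $B_3$ is a prism over the triangle $OAO_1$, and is full by Lemma~\ref{prism}. The cell between $B_3$ and $D_0$ is $\conv(O,A,B_3,O_1,D_0,E_0)$. It has axis $OE_0$ and a large bottom slice, so it is full.

Cut the last cell by the plane $x=\xi_4z$, where $\xi_4\approx2r$. The right part is a prism over the triangle with vertices $A$, $O_1$, $(0,g(1),1)$, so it is full. The left part is a pyramid with apex $A$. Its base, at level $1$, contains $[r,\xi_4]\times[0,g(1)]$. Thus the base is large and contains a point of $A+\ZZ^3$. The volume of the pyramid is an integer because all the other volumes are, so Lemma~\ref{spindle} applies.
\end{proof}

\section{General lines on blocks}

\begin{Setup}\label{blocks}
For $0<h\le\ell$, let $T=\{0\le z\le h,\ 0\le x\le\ell-z\}$. A \emph{block} is a polytope
$$P(\ell,h,B)=\{(x,z)\in T,\ 0\le y\le B(x,z)\},$$
where $B=b+\beta x+\beta'z\ge0$ on $T$ and $\beta,\beta'\in\{0,\pm2\}$. We translate pieces of blocks back to this position without comment.

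Fix $K=3R^*$. For $\gamma\in[2/5,3/5]$, a \emph{floor} with parameter $\gamma$ consists of $K$ profiles $(1-z/\gamma)_+$. A \emph{ceiling} with parameter $\gamma$ has $K$ members. Each member consists of a profile $(1-(h-z)/\gamma)_+$ and a leg with the same constant $c$. Ceilings occur only when $\ell-h\ge1$.

We assign a \emph{mass} to each condition. A point of weight $u$ has mass $u^3$, a leg has mass $3h$, and a profile $\psi$ has mass $6\int_T\psi$. A line has the mass of the profile $(1-z)_+$. A member of a ceiling has the mass of the profile
\begin{equation}\label{ceil}
\max\{0,\ 1-(h-z)/\gamma,\ 1-x\}.
\end{equation}
Thus a line has mass $3\ell-1$ when $h\ge1$. When $h\ge\gamma$, a floor and a ceiling have masses
$$K(3\ell\gamma-\gamma^2)\qquad\text{and}\qquad K\bigl(3(\ell-h)\gamma+\gamma^2-2\gamma+3h\bigr).$$
A list is \emph{balanced} if its total mass is $\vol P$. It is \emph{standard} if it consists of lines, legs, at most one floor and at most one ceiling.
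\end{Setup}

Floors and ceilings are the two parts of lines that straddle a cut. They supply a real parameter with which to balance the pieces.

\begin{Lemma}\label{horizontal}
Let $\cC$ be a standard list on $P(\ell,h,B)$, with $k_0+K+k_1$ lines and $\sigma$ legs. Cut at a level $h_0\in[3/4,h-1]$, and let $\gamma\in[2/5,3/5]$. Form the following two lists, omitting any floor or ceiling that $\cC$ lacks.
\begin{itemize}
\item The lower block gets $k_0$ lines, $\sigma+k_1$ legs, the old floor, the $K$ legs of the old ceiling, and a new ceiling with parameter $1-\gamma$.
\item The upper block gets $k_1$ lines, $\sigma$ legs, the old ceiling, and a new floor with parameter $\gamma$. If $h_0=1-\delta<1$, it also gets a \emph{spill}: $k_0$ profiles which, in its own coordinates, equal $(\delta-z)_+$.
\end{itemize}
The masses of the two lists add up to that of $\cC$. If both lists kill their blocks, then $\cC$ kills $P$.
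\end{Lemma}

\begin{proof}
The statement on masses follows from the formulas in Set-up~\ref{blocks}. For the second statement, follow the proof of Lemma~\ref{cut} with $\phi=(z-h_0)_+$. Write
$$F_\tau=\sum_jf_j(\tau;X,Y)\,\tau^{m(z_j-h_0)_+}Z^j,\qquad f_j(\tau;X,Y)\to f_j(X,Y),$$
where $z_j$ is the level of $Z^j$. Place the lines at
$$Y=c,\qquad Z=\tau^{-\theta}(c'+c''X),$$
with $\theta=0$ for $k_0$ of them, $\theta=\gamma$ for $K$ of them, and $\theta=1$ for the rest. A line with $\theta>0$ contributes a leg to the lower block. It remains to find the new profiles.

Let $\mu=\lfloor m\rfloor+1$ and $\omega(z)=(z-h_0)_+-\theta z$. For $e<\mu$ and general $X$, the Laurent polynomial
$$\sum_j\partial_Y^ef_j(\tau;X,c)\,(c'+c''X)^j\,\tau^{m\omega(z_j)}\,W^j$$
vanishes to order at least $\mu-e$ at $W=1$. By the Vandermonde determinant, any set of at most $\mu-e$ of its coefficients can be expressed as fixed linear combinations of the others. Hence $\partial_Y^ef_j(X,c)=0$ whenever at most $\mu-e$ indices $j'$ satisfy $\omega(z_{j'})\le\omega(z_j)$.

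Let $\Lambda$ be the length of the interval $\{z\ge0\mid\omega(z)\le\omega(z_j)\}$. There are at most $\lfloor m\Lambda\rfloor+1$ such indices, so $f_j$ vanishes to order at least $m(1-\Lambda)$ at $Y=c$. For $\theta=\gamma$ we have $\Lambda\le(z_j-h_0)/\gamma$ above the cut, and $\Lambda\le(h_0-z_j)/(1-\gamma)$ below it. This gives the new floor and ceiling. For $\theta=0$ and $z_j\ge h_0$ we have $\Lambda=z_j$, which gives the spill.
\end{proof}

\begin{Remark}\label{balance}
Suppose that $\cC$ is standard and balanced, with $k$ lines and $\sigma$ legs. Let $v(z)$ be the volume of the part of $P$ above level $z$, and put
$$\kappa(z)=\frac{v(z)-3\sigma(h-z)}{3(\ell-z)-1}.$$
Then $k=\kappa(0)+O(1)$. As $\gamma$ crosses $[2/5,3/5]$, the mass of the new floor grows by $K/5$ times the mass of a line in the upper block. So we can choose $k_1$ and $\gamma$ to balance both lists. The solution satisfies
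$$k_1=\kappa(h_0)+O(1+k\delta^2),$$
where $\delta=(1-h_0)_+$. It has $k_0,k_1\ge0$ as soon as $\kappa(h_0)$ and $\kappa(0)-\kappa(h_0)$ are large compared with this error.

The errors do not accumulate under repeated cuts, because masses are additive and the whole part above each cut is balanced. Each piece therefore receives a number of lines equal to the decrease of $\kappa$ across it, up to an error of the same size.
\end{Remark}

Away from the slanted side of a block, arms and legs are enough.

\begin{Lemma}\label{vertical}
Let $\cC$ be a balanced standard list on $P(\ell,h,B)$, where $h\ge1$, with $k$ lines and $\sigma$ legs. Let $\Psi(z)$ be the sum of the profiles in its floor and ceiling. Let $0<L\le\ell-h-1$. Suppose that $\Psi\le b'+\beta'z$ on $[0,h]$ and $b'\le b+\beta x$ on $[0,L]$. Assume that
$$Q=\{0\le z\le h,\ \Psi(z)\le y\le b'+\beta'z\},\qquad Q'=\{0\le x\le L,\ b'\le y\le b+\beta x\}$$
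are large, that $\vol Q=k$, and that $\sigma'=\vol Q'$ is an integer.

Then the list obtained by replacing $\sigma$ with $\sigma-\sigma'$ satisfies the equation of balance on $P\cap\{x\ge L\}$. If $\sigma'\le\sigma$ and this list kills that block, then $\cC$ kills $P$.
\end{Lemma}

\begin{proof}
Cut at $x=L$. Give $\sigma'$ legs to the left part and everything else to the right part. By Lemma~\ref{cut}(b), the left part also receives $k$ arms and the profiles. Remove the profiles by Lemma~\ref{rules}(c), and cut by $y=b'+\beta'z$. Up to an integer shear, this leaves the prisms $[0,L]\times Q$ and $Q'\times[0,h]$. By Proposition~\ref{polygon}, the arms kill the first and the legs kill the second. The left part has volume $3Lk+6L\int\Psi+3h\sigma'$, which is exactly the decrease in mass.
\end{proof}

Near the slanted side we use the following specialization, which turns two lines into a general point.

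\begin{Lemma}\label{pair}
Let $u\le1$ and $B\ge2$. If $\cC$ and one point of weight $u$ kill $P(\ell,u,B-2+u)$, then $\cC$ and two lines kill $P(\ell,u,B)$. This replacement preserves balance.
\end{Lemma}

\begin{proof}
Two lines have mass $6(2-u)(\ell u-u^2/2)+u^3$, which proves the last statement.

Suppose that $\cC$ and two lines do not kill the larger block. Raising solutions to a fixed power and scaling the frame preserves all conditions, since profiles are convex. So we may assume that the multiplicity along each line is at least an integer $\mu\ge m+1$. After division by a power of $Z$, the solutions are polynomials in $Z$ of degree at most $\nu=\lfloor mu\rfloor+1\le\mu$.

Let $p=(X_0,c,Z_0)$ be a general point. Take the lines $\{Y=c,\ Z=q_1(X)\}$ and $\{Y=c+\tau,\ Z=q_2(X)\}$, where $q_1\ne q_2$ and $q_i(X_0)=Z_0$. For fixed $X\ne X_0$, write
$$F_\tau=\sum_{j=0}^\nu h_j(Y)\,(Z-q_1)^j(Z-q_2)^{\nu-j}.$$
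The two multiplicity conditions show that $(Y-c)^{\mu-j}(Y-c-\tau)^{\mu-\nu+j}$ divides $h_j$. Hence the limit has the form $F=(Y-c)^{2\mu-\nu}G$.

In every direction transverse to the plane $Y=c$, there is a secant meeting our two lines at distinct points that tend to $p$. So $F$ has multiplicity at least $2\mu$ at $p$, and $G$ has multiplicity at least $\nu>mu$ there. Since $2\mu-\nu\ge m(2-u)$, the polynomial $G$ belongs to the smaller block. It still satisfies $\cC$, which is a contradiction.
\end{proof}

In the rest of the paper the data depend on a parameter $a\to\infty$, and the symbols $O$ and $o$ refer to this limit. We can now treat a single layer.

\begin{Proposition}\label{layer}
For every $\epsilon>0$ there is an $\ell_0$ with the following property. Let $P=P(\ell,u,B)$, where $\ell_0\le\ell=O(1)$, $u\le1$, $u\to1$ and $b\to\infty$. Let $\cC$ be a balanced list consisting of a standard list with $k$ lines, where
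$$\epsilon b\le k\le(2-\epsilon)b,$$
and possibly a spill with $\delta\to0$, $k_0\delta\to\infty$ and $k_0\delta=o(b)$. Then $\cC$ kills $P$ for $a\gg0$.
\end{Proposition}

\begin{proof}
In error terms involving $\ell$, the constants depend only on $\epsilon$. Put $b_1=b-k/2\ge\epsilon b/2$. Choose an integer $p$, within $2$ of $(1-\ell^{-1/2})b_1/\ell$, such that $p'=p-\beta'$ has the parity of $k$. Then $0\le p'\le k$. Each of the following steps preserves balance.

\emph{Step 1: the lines.} For $p'$ of the lines, let $c',c''\to0$. Each becomes the profile $1-z$. Remove these profiles by Lemma~\ref{rules}(c) and an integer shear. Apply Lemma~\ref{pair} to the other lines in pairs. We obtain a block whose upper bound has slope $p$ in $z$, and $(k-p')/2$ points of weight $u$ in place of the lines.

\emph{Step 2: floor, ceiling and spill.} Send the legs of the ceiling to $X=0$. Its members become the profiles \eqref{ceil}. For each of the three groups that is present, let $\Psi$ be the sum of its profiles. Cut off a strip $0\le y\le y_1$ and give the group to it. By Lemma~\ref{rules}(c) and a reflection, it remains to kill $\{0\le y\le y_1-\Psi\}$ over $T$. Choose $y_1\in\max\Psi+R^*+[0,1]$ so that this polytope has volume in $u^3\ZZ$.

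Reflect in $z$ in the cases of the ceiling and the spill, and scale by $1/u$. Then Proposition~\ref{strip} applies. Indeed, for a floor or ceiling the corner is at level $\gamma/u\in[2/5,2/3]$ and lies at least $K/3$ above the chord. For a ceiling, the term $1-x$ in \eqref{ceil} supplies the bound $\lambda$. For a spill, the level of the corner tends to $1$ and its height above the chord tends to infinity. Altogether the strips use $o(b)$ points.

\emph{Step 3: the legs.} We are left with the legs and $k_2$ points of weight $u$, on the polytope $\{(x,z)\in T,\ 0\le y\le b_2+\beta x+pz\}$. Here
$$k_2=\tfrac k2\,(1+O(\ell^{-1})),\qquad b_2=b_1(1+O(\ell^{-1})).$$
In particular, $e=b_2-(p-\beta)\ell=b_1(\ell^{-1/2}+O(\ell^{-1}))$ tends to $+\infty$.

Use $\xi=y+(p-\beta)x$ as a coordinate in place of $y$. The chord in the $x$-direction is
$$\max\Bigl\{0,\frac{\xi-b_2}{p}-z\Bigr\}\le x\le\min\Bigl\{\ell-z,\frac{\xi}{p-\beta}\Bigr\}.$$
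Since $e>0$, its length is $\min\{\ell-z,\ \xi/(p-\beta),\ \ell-(\xi-b_2)/p\}$. Shake in $x$ and return to the coordinate $y$. By Lemma~\ref{rules}(a), it suffices to kill
$$P'=\{(x,z)\in T,\ 0\le y\le e+(2p-\beta)(\ell-x)\}.$$

Put $y_0=e+(2p-\beta)u=b_1(\ell^{-1/2}+O(\ell^{-1}))$. Choose $x_0$ so that
$$P''=P'\cap\{x\ge x_0,\ y\le y_0\}$$
has volume $k_2u^3$. This volume lies between $6uy_0(\ell-x_0-1)$ and $6uy_0(\ell-x_0)$. Hence $\ell-x_0$ lies between two positive multiples of $\sqrt\ell$ that depend only on $\epsilon$. For large $\ell_0$, both $x_0$ and $\ell-x_0$ exceed $R^*+1$.

In the coordinates $x'=\ell-z-x$ and $z'=u-z$, the upper bound of $P''$ is
$$\min\{y_0,\ y_0+(2p-\beta)(x'-z')\}.$$
So the $k_2$ points kill $P''$ by Proposition~\ref{strip}.

Finally, take the fan around the line $\{x=x_0,\ y=y_0\}$ with directions $(1,0)$, $(0,-1)$ and $(-1,\theta)$, where $0<\theta\le1$. One cell is $P''$. The other two lie in $\{x\le\ell-u\}$, so they are products of large quadrilaterals with $[0,u]$. By balance, the volumes of the quadrilaterals add up to the number of legs. Choose $\theta$ so that both are integers, and apply Proposition~\ref{polygon}.
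\end{proof}

The main result of this section assembles many layers.

\begin{Proposition}\label{block}
Fix $\epsilon>0$. Let $\cC$ be a balanced standard list on $P(\ell,H,B)$, and put $\rho=-\kappa'/2$, with $\kappa$ as in Remark~\ref{balance}. Suppose that
$$H,\qquad \ell-H,\qquad \rho(z),\qquad B(x,z)-\rho(z)$$
all lie in $[\epsilon a,a/\epsilon]$ throughout $T$. Then $\cC$ kills $P$ for $a\gg0$.
\end{Proposition}

\begin{proof}
Put $J=R+1$ and $M=\lceil(H+\sqrt H)/J\rceil$. Then $h=H/M$ equals $J-\delta$, where $\delta>0$ has order $a^{-1/2}$. By Lemma~\ref{horizontal} and Remark~\ref{balance}, we can cut $P$ into $M$ balanced blocks of height $h$. All estimates below are uniform over these blocks.

Consider one of them, and write its number of lines as $2h\rho_0$. Up to $O(1)$, the number $\rho_0$ is a mean value of $\rho$. So $\rho_0$ and $B-\rho_0$ lie in $[\epsilon a/2,2a/\epsilon]$ on this block.

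Let $\ell_1$ be a large constant depending on $\epsilon$. Apply Lemma~\ref{vertical}, with $b'=\rho_0+O(1)$ determined by $\vol Q=2h\rho_0$. Choose $L$ so that $\vol Q'$ is an integer and the remaining block has base length $\ell'\in[\ell_1,\ell_1+1]$. On the remaining block, $B=b''+O(1)$ for a constant $b''$. By balance, its number of legs is
$$2\ell'(b''-\rho_0)-hb''+\tfrac23\rho_0+O(1),$$
which is positive when $\ell_1$ is large. Its function $\kappa$ is
$$\kappa(z)=(h-z)\,\frac{2\rho_0(3\ell'-1)-3b''z}{3(\ell'-z)-1}+O(1).$$
This differs from $2\rho_0(h-z)$ by at most $Ca/\ell_1+O(1)$, where $C$ depends only on $\epsilon$.

Cut this block at the levels $h-1,h-2,\ldots,1-\delta$, in that order, keeping all pieces balanced. Since $a\delta^2=O(1)$, each layer receives $2\rho_0$ lines, up to an error of at most $2Ca/\ell_1+o(a)$. For large $\ell_1$, the ratio of this number to $b''$ lies in $[\epsilon',2-\epsilon']$, where $\epsilon'>0$ depends only on $\epsilon$. Only the last cut produces a spill, and for it $k_0\delta$ has order $\sqrt a$. If $\ell_1\ge\ell_0(\epsilon')+J$, then Proposition~\ref{layer} applies to every layer.
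\end{proof}

\section{Very general lines in $\PP^3$}

Let $a=t_s/2$. Then
$$4a^3=s(3a-1),\qquad s\sim\tfrac43a^2.$$
The block $\Pi=P(a,a,2x+2z)$ has volume $4a^3$, so $s$ lines form a balanced list on it. Proposition~\ref{block} does not apply directly, because $B$ vanishes at the origin and the base is a triangle. We deal with these two difficulties in turn.

\begin{Proposition}\label{Pi}
For all sufficiently large $s$, a list of $s$ lines kills $\Pi$.
\end{Proposition}

\begin{proof}
The part of $\Pi$ above level $z$ has volume $v(z)=(a-z)^2(4a+2z)$.

\emph{Step 1: the first cut.} We apply Lemma~\ref{horizontal} at a level $h$. We want both lists to be balanced, and also
\begin{equation}\label{apex}
k_0=2h^2-K(1-\gamma).
\end{equation}
Given \eqref{apex}, the equation of balance is
$$(s-2h^2)\bigl(3(a-h)-1\bigr)+K\gamma(1-\gamma)=v(h).$$
Put $h=a\theta$ and divide by $a^3$. The equation tends to $2\theta(1-\theta)(1-2\theta)=0$, which has the simple root $\theta=1/2$. By the implicit function theorem there is a solution $h(\gamma)\sim a/2$ for $\gamma\in[2/5,3/5]$, with $dh/d\gamma=O(a^{-2})$. The right side of \eqref{apex} therefore varies by $K/5+o(1)>1$. Choose $\gamma$ so that it is an integer. Then $k_0\sim a^2/2$ and $k_1\sim5a^2/6$.

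\emph{Step 2: the lower block.} Apply Lemma~\ref{vertical} with $b'=0$, choosing $L\sim a/4$ so that $\vol Q'=2L^2$ is an integer. The equality $\vol Q=k_0$ is \eqref{apex}. The remaining block has $k_1-2L^2\sim\frac{17}{24}a^2$ legs.

Put $w=3/4-z/a$, which in the limit ranges over $[1/4,3/4]$. On this block, uniformly,
$$\frac{\kappa}{a^2}\to\frac1w\int_{1/4}^w\Bigl(4r-2r^2-\frac{17}{24}\Bigr)dr=2w-\frac23w^2-\frac{17}{24}+\frac1{16w},$$
$$\frac\rho a\to1-\frac23w-\frac1{32w^2}\ge\frac13.$$
Also $B/a\ge2-2w+o(1)$. Hence $(B-\rho)/a$ is, in the limit, at least
$$1-\frac43w+\frac1{32w^2}\ge\frac1{18}.$$
So Proposition~\ref{block} applies.

\emph{Step 3: the middle block.} Fix a small $\eta>0$. Choose $c\sim\eta a$ so that $k=v(a-c)/(3c-1)$ is an integer. Cut the upper block at level $a-c$ by Lemma~\ref{cut}(a), giving $k$ lines to the top. Both parts are balanced. On the middle block, in the original coordinates,
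$$\kappa(z)=\frac{v(z)}{3(a-z)-1}-k,\qquad \rho(z)=\frac{a+2z}3+o(a).$$
Here $B\ge2z$ and $z\ge h$, so $B-\rho\ge a/3+o(a)$. Proposition~\ref{block} applies again.

\emph{Step 4: the top block.} Its base is a triangle with barycentric coordinates $x_1,x_2,x_3\ge0$ of sum $c$, and on it $B=2a(1+O(\eta))$. Permutations of the $x_i$ correspond to permutations of the homogeneous coordinates $[1:X:Z]$, so they preserve lines.

Take $c_1,c_2,c_3\ge c/4$ of sum $c$, and read indices modulo $3$. Choose affine functions with $\phi_{i-1}-\phi_i=x_i-c_i$. The cells are
$$P_i=\{x_i\le c_i,\ x_{i+1}\ge c_{i+1}\}.$$
In the coordinates $z=x_i$ and $x=x_{i+1}-c_{i+1}$, the cell $P_i$ is a block with base length $c_i+c_{i-1}$ and height $c_i$. Give it $n_i$ lines. By Lemma~\ref{cut}(a) it also receives $n_{i-1}$ legs. The equations of balance are
$$n_i\bigl(3(c_i+c_{i-1})-1\bigr)+3c_in_{i-1}=\vol P_i\qquad(i=1,2,3).$$
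This system is diagonally dominant. It has a unique real solution, continuous in the $c_i$, and adding the equations gives $n_1+n_2+n_3=k$.

If we replace $B$ by $2a$ and omit the term $-1$, the solution is $n_i=2ac_i$, and each cell has $\rho=a$. For the actual system and large $a$ we therefore have
$$n_i=2a\bigl(c_i+O(\eta c)\bigr),\qquad\rho=a(1+O(\eta)),$$
with absolute implied constants. Let $\eta$ be small. By Brouwer's fixed point theorem, the image of $(c_i)\mapsto(n_i)$ contains every point of the plane $\sum n_i=k$ within distance $2$ of $(k/3,k/3,k/3)$. So we can choose the $c_i$ to make all $n_i$ positive integers. Proposition~\ref{block} then applies to the three cells.
\end{proof}

For given $d,m_1,\ldots,m_s$, consider the $s$-tuples of lines for which some surface of degree $d$ has multiplicity at least $m_i$ along $L_i$. As in Remark~\ref{closed}, they form a closed subset of the $s$-th power of the Grassmannian. We call a tuple \emph{very general} if it avoids all those subsets that are proper. We can now prove Conjecture~\ref{C}.

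\begin{Theorem}\label{main}
There is an integer $s_0$ such that, for every $s\ge s_0$, the ideal $I$ of $s$ very general lines in $\PP^3_{\CC}$ satisfies $\wa(I)=t_s$.
\end{Theorem}

\begin{proof}
By \eqref{upper}, it suffices to exclude a surface of degree $d<t_s\mu$ with multiplicity at least $\mu$ along the lines. If one exists for very general lines, one exists for all $s$-tuples of lines. Put $m=d/t_s<\mu$.

Take affine coordinates $X,Y,U$, and put $Z=U-XY$. If a polynomial of degree at most $d$ is divisible by $Z^j$, the quotient has degree at most $d-2j$. Its restriction to the quadric $Z=0$ then has degree at most $d-2j$ in each of $X$ and $Y$. Use lines of the form
$$Y=c-\tau c_2X,\qquad U=cX+\tau(c_0+c_1X).$$
On such a line, $Z=\tau(c_0+c_1X+c_2X^2)$. Choose a basis adapted to the powers of $Z$, rescale $Z$ by $\tau$, and pass to the limit. We find that, for any $s$ curves $\{Y=c,\ Z=c_0+c_1X+c_2X^2\}$, some nonzero element of $V(P)$ has multiplicity $>m$ along all of them. Here the frame is $(m,0)$ and
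$$P=\{z\ge0,\ 0\le x\le2a-2z,\ 0\le y\le2a-2z\}.$$

Now replace $c_2$ by $\tau c_2$, and take the limit in the proof of Lemma~\ref{cut} with $\phi=(x+z-a)_+$. In the cell $x+z\le a$, the curves tend to the lines $Z=c_0+c_1X$. In the other cell they tend to $Z=c_1X+c_2X^2$. The substitution $X'=1/X$, $Z'=Z/X^2$ turns these into the lines $Z'=c_2+c_1X'$. It identifies the second cell with the first, through $x\mapsto2a-x-2z$.

One of the two limits is nonzero. Hence $s$ lines do not kill
$$\{x,z\ge0,\ x+z\le a,\ 0\le y\le2(a-z)\}.$$
Exchanging $z$ and $a-x-z$ preserves lines and turns this polytope into $\Pi$. This contradicts Proposition~\ref{Pi}.
\end{proof}

As in Nagata's conjecture, the inequality is strict and extends to unequal multiplicities. We take $s_0\ge3$.

\begin{Corollary}\label{strict}
For $s\ge s_0$, the number $\wa(I)$ is algebraic of degree three. Every surface of degree $d$ with multiplicities $m_1,\ldots,m_s$ along $s$ very general lines satisfies
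$$d>\frac{t_s}{s}\sum_{i=1}^sm_i.$$
\end{Corollary}

\begin{proof}
A rational root $r$ of $t^3-3st+2s$ is an integer with $s(3r-2)=r^3$. Then $3r-2$ divides $8$, which forces $s\le2$. So the cubic is irreducible.

A surface as in the statement exists for every $s$-tuple of lines, and in particular for all cyclic permutations of the given one. The union of these $s$ surfaces has degree $sd$ and multiplicity at least $\sum m_i$ along each line. Theorem~\ref{main} gives $sd\ge t_s\sum m_i$. Equality is impossible because $t_s$ is irrational.
\end{proof}

\begin{Corollary}\label{rees}
For $s\ge s_0$, the symbolic Rees algebra $\bigoplus_{m\ge0}I^{(m)}$ of $s$ very general lines in $\PP^3_{\CC}$ is not finitely generated.
\end{Corollary}

\begin{proof}
Suppose it were generated over the coordinate ring by finitely many forms $f_i\in I^{(m_i)}$ with $m_i\geq1$. Then $\wa(I)$ would equal the rational number $\min_i\deg(f_i)/m_i$, contrary to Corollary~\ref{strict}.
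\end{proof}

\end{document}
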